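\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand\EE{\mathbb E}
\newcommand\Prob{\mathbb P}
\newcommand\NN{\mathbb N}
\newcommand\Z{\mathbb Z}
\newcommand\F{\mathbb F}
\newcommand\I{\mathbf 1}
\newcommand\id{\mathrm{id}}
\newcommand\dup{\mathrm{d}}
\newcommand\eup{\mathrm{e}}
\DeclareMathOperator\supp{supp}
\DeclareMathOperator\spn{span}

\title{Critical rates of return for the Liouville property\\ of random walks on groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Peres and Zheng proved that a symmetric random walk of finite entropy on a group is Liouville if its return probability is $\exp[-o(\sqrt n)]$, and asked about the rate $\exp[-C\sqrt n]$. We show that this rate also implies the Liouville property, and that the true threshold is $\exp[-C\sqrt{n\log\log n}]$. More precisely, a series test characterizes the lower bounds on the return probability which force the Liouville property. No entropy assumption is needed, and the test is sharp already for finitely supported walks on solvable groups. We derive it from a criterion involving moments of subordinators, which also gives a sharp tail condition for walks with long jumps.
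\end{abstract}

\section{Introduction and main result}\label{sec1}

The decay of the return probability and the space of bounded harmonic functions are two basic invariants of a random walk on a group; see \cite{KV83} and the survey \cite{Zhe22}. If a symmetric walk has exponentially decaying return probability, then it has non-constant bounded harmonic functions. The aim of this paper is to find out how slow the decay can be when such functions exist.

Let $G$ be a countable group with identity $\id$, and let $\mu$ be a symmetric probability measure on $G$ which is \emph{generating}, i.e.\ its support generates $G$. The random walk $X_n=g_1\cdots g_n$ has independent steps of law $\mu$. The law of $X_n$ is the convolution power $\mu^n$, and the transition operator is $P_\mu u(x)=\sum_g u(xg)\mu(g)$. We call $\mu$ \emph{Liouville} if all bounded solutions of $P_\mu u=u$ are constant. Let $h=h(\mu)\in[0,\infty]$ be the entropy of the Poisson boundary, see \eqref{entropy} below. It vanishes if and only if $\mu$ is Liouville. If the Shannon entropy $H(\mu)$ is finite, then $h=\lim_n H(\mu^n)/n$, cf.\ \cite{Der80,KV83}. We measure the rate of return by
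$$
    \gamma_\mu(n):=-\log\mu^{2n}(\id),\quad n\in\NN.
$$
By the spectral theorem, $\gamma_\mu(n)$ is non-decreasing and $\gamma_\mu(n)/n$ is non-increasing.

Slow decay was linked to the Liouville property by Gournay \cite{Gou16} and by Saloff-Coste and Zheng \cite{SZ16}. Peres and Zheng \cite{PZ20} improved these results: $\mu$ is Liouville if $H(\mu)<\infty$ and $\gamma_\mu(n)=o(\sqrt n)$. In the other direction, Kotowski and Vir\'ag \cite{KoV15} constructed a finitely supported non-Liouville walk with $\gamma_\mu(n)\leq n^{1/2+o(1)}$. Whether $\gamma_\mu(n)=O(\sqrt n)$ implies the Liouville property is posed as an open problem in \cite{PZ20}. This is the rate of simple random walk on the lamplighter group over $\Z^2$. We do not know of later results which narrow the gap.

Our approach uses Bochner's subordination. A \emph{subordinator} $S=\{S_t:t\geq0\}$ is a non-decreasing L\'evy process starting at $0$. Its law is determined by $\EE\,\eup^{-uS_t}=\eup^{-t\phi(u)}$, where
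\begin{equation}\label{bern}
    \phi(u)=bu+\int_{(0,\infty)}\left(1-\eup^{-uy}\right)\nu(\dup y),\quad u\geq0,
\end{equation}
is a \emph{Bernstein function} with drift $b\geq 0$ and L\'evy measure $\nu$, see \cite{SSV12}. In particular, $\phi$ is continuous, non-decreasing and concave, with $\phi(0)=0$. Deng, Schilling and Song \cite{DSS17} studied convergence to equilibrium under the time change $S$ in two steps. First, a rate $r(t)$ for the original process becomes the rate $\EE\,r(S_t)$ for the subordinate process. Second, this moment is estimated from the characteristics of $S$. The same moment appears below, with a return probability in the role of $r$. Subordination of random walks on groups, and its use for measures with heavy tails, is due to Bendikov and Saloff-Coste \cite{BS12a,BS12b}.

Here is our main result. We use the convention $1/\infty=0$.

\begin{thm}\label{main}
\begin{enumerate}
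\item[\upshape a)]
    Let $\mu$ be a symmetric generating probability measure on a countable group. If $\mu$ is not Liouville, then
    $$
        \sum_{n=1}^\infty\frac1n\exp\left[-c\,\frac{\gamma_\mu(n)^2}{n}\right]<\infty
        \quad\text{for every $c>\frac1{8h}$}.
    $$
\item[\upshape b)]
    Let $\gamma:\NN\to(0,\infty)$ be non-decreasing, with $\gamma(n)/n$ non-increasing, and assume that
    \begin{equation}\label{test}
        \sum_{n=1}^\infty\frac1n\exp\left[-c\,\frac{\gamma(n)^2}{n}\right]<\infty
        \quad\text{for some $c>0$}.
    \end{equation}
    Then there are a solvable group of derived length at most three and a finitely supported symmetric generating measure $\mu$ on it, such that $\mu$ is not Liouville and $\gamma_\mu(n)=O(\gamma(n))$.
\end{enumerate}
\end{thm}

If $\gamma$ is non-decreasing and $\gamma(N)\leq C\sqrt N$, then the terms with $N/2<n\leq N$ contribute at least $\frac12\eup^{-2cC^2}$ to the series in \eqref{test}. Hence \eqref{test} implies $\gamma(n)/\sqrt n\to\infty$. Comparing also with $\sum 1/(n\log n)$, we obtain the answer to the question of Peres and Zheng, and the exact threshold.

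\begin{cor}\label{cor}
A symmetric generating measure $\mu$ is Liouville if $\liminf_n\gamma_\mu(n)/\sqrt n<\infty$. Moreover,
\begin{equation}\label{lil}
    h(\mu)\leq\limsup_{n\to\infty}\frac{\gamma_\mu(n)^2}{8\,n\log\log n},
\end{equation}
so $\mu$ is Liouville if $\gamma_\mu(n)=o(\sqrt{n\log\log n})$. There is a finitely supported symmetric generating measure which is not Liouville and satisfies $\gamma_\mu(n)=O(\sqrt{n\log\log n})$.
\end{cor}

The same iterated logarithm appears in the critical tail condition on a given group. We write $|g|$ for the word length.

\begin{thm}\label{tails}
Let $\delta\in(0,\frac12)$ and $\alpha:=2\delta/(1-\delta)$.
\begin{enumerate}
\item[\upshape a)]
    Assume that $G$ carries a finitely supported symmetric generating measure $\eta$ with $\gamma_\eta(n)=O(n^\delta)$. Then every symmetric generating measure $\mu$ on $G$ with
    \begin{equation}\label{tail}
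        \mu\{g:|g|>R\}=o\left(R^{-\alpha}\log\log R\right),\quad R\to\infty,
    \end{equation}
    is Liouville.
\item[\upshape b)]
    For every $\delta\in(\frac13,\frac12)$ the assertion becomes false if $o$ is replaced by $O$ in \eqref{tail}, even for solvable groups and measures of finite entropy.
\end{enumerate}
\end{thm}

\begin{rem}
Moment conditions for the Liouville property were obtained in \cite{SZ16,PZ20}. The new points in Theorem~\ref{tails} are the critical tail $R^{-\alpha}$ and its exact correction. We do not decide whether b) extends to $\delta\leq\frac13$, nor whether the constant $8$ in \eqref{lil} is optimal.
\end{rem}

Section~\ref{sec2} contains two estimates for the moments $\EE\,r(S_t)$. In Section~\ref{sec3} we combine them with a Borel--Cantelli argument for the entropy and obtain an integral test for these moments. A deterministic clock then gives Theorem~\ref{main}\,a), and a compound Poisson clock gives Theorem~\ref{tails}\,a). The examples for parts b) are constructed in Section~\ref{sec4}, and two elementary lemmas are deferred to the appendix. Throughout, $\ell(x):=\log\log(\eup^\eup+x)$, and $C$ denotes positive constants which may change from line to line.

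\section{Moment estimates for subordinators}\label{sec2}

Let $F$ be the distribution function of a probability measure on $[0,2]$, and let $S$ be a subordinator with Bernstein function $\phi$. Set
\begin{equation}\label{defGamma}
    r(s):=\int_{[0,2]}\eup^{-s\lambda}\,F(\dup\lambda),
    \qquad
    \Gamma(t):=-\log\EE\,r(S_t).
\end{equation}
Part a) of the next theorem recovers information on $F$ from a single moment. Part b) bounds the moments in the critical case.

\begin{thm}\label{moments}
\begin{enumerate}
\item[\upshape a)]
    For every $\varepsilon>0$ there is an $L_0=L_0(\varepsilon)>0$ with the following property. If $t>0$ and $L\geq\max\{L_0,(1+\varepsilon)\Gamma(t)\}$, then there exist $\lambda\in[0,2]$ and $k\in[L/4,L]$ such that
    $$
        F(\lambda)\geq\eup^{-k},\qquad
        \phi(\lambda)\leq\frac Lt,\qquad
        k\,\phi(\lambda)\leq\frac{L^2}{4t}.
    $$
\item[\upshape b)]
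    Let $\delta\in(0,\frac12)$ and $\alpha=2\delta/(1-\delta)$. Assume that $r(s)\geq c\,\eup^{-\theta s^\delta}$ for some $c,\theta>0$ and all $s\geq0$, and that $\phi(u)=o\big(u^{\alpha/2}\ell(1/u)\big)$ as $u\downarrow0$. Then
    $$
        \Gamma(t)=o\left(\sqrt{t\,\ell(t)}\right),\quad t\to\infty.
    $$
\end{enumerate}
\end{thm}

\begin{rem}
If $\nu$ dominates the L\'evy measure of a $\kappa$-stable subordinator, then \cite[Theorem 2.1\,a)]{DSS17} gives $\EE\,\eup^{-\theta S_t^\delta}\leq\exp[-Ct^{\delta/(\kappa(1-\delta)+\delta)}]$ for large $t$. The exponent equals $\frac12$ exactly for $\kappa=\alpha/2$. Part b) is a bound in the opposite direction at this value of $\kappa$.
\end{rem}

\begin{proof}[Proof of Theorem~\ref{moments}]
a) Choose $L_0$ such that $L-\log(1+L)>L/(1+\varepsilon)$ for all $L\geq L_0$. By Tonelli's theorem,
$$
    \eup^{-\Gamma(t)}=\int_{[0,2]}\eup^{-t\phi(\lambda)}\,F(\dup\lambda)
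    =\int_0^\infty\eup^{-y}F(\lambda_y)\,\dup y,
$$
where $\lambda_y:=\max\{\lambda\in[0,2]:t\phi(\lambda)\leq y\}$. Suppose that $F(\lambda)<\eup^{t\phi(\lambda)-L}$ for all $\lambda\in[0,2]$. Then $F(\lambda_y)\leq1\wedge\eup^{y-L}$, and so
$$
    \eup^{-\Gamma(t)}\leq(1+L)\eup^{-L}<\eup^{-L/(1+\varepsilon)}.
$$
This contradicts the choice of $L$. Thus, for some $\lambda$, the number $y:=t\phi(\lambda)$ satisfies $F(\lambda)\geq\eup^{y-L}$. In particular, $y\leq L$. The assertion follows with $k:=\max\{L-y,L/4\}$, since both $(L-y)y$ and $Ly/4$ are at most $L^2/4$.

\medskip\noindent b)
Distinguishing the cases $s\geq(\theta/u)^{1/(1-\delta)}$ and $s<(\theta/u)^{1/(1-\delta)}$, we see that
$$
    \theta s^\delta\leq us+\theta^{1/(1-\delta)}u^{-\alpha/2},\quad s\geq0,\;u>0.
$$
Insert $s=S_t$ and use the Laplace transform of $S_t$ to get
$$
    \Gamma(t)\leq-\log c+t\phi(u)+\theta^{1/(1-\delta)}u^{-\alpha/2}.
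$$
Given $\varepsilon>0$, take $u=(\varepsilon t\ell(t))^{-1/\alpha}$. For large $t$ we have $\ell(1/u)\leq2\ell(t)$ and $\phi(u)\leq\varepsilon u^{\alpha/2}\ell(1/u)$. Therefore,
$$
    \Gamma(t)\leq-\log c+\big(2+\theta^{1/(1-\delta)}\big)\sqrt{\varepsilon t\ell(t)},
$$
and $\varepsilon$ was arbitrary.
\end{proof}

\section{Proofs of Theorems~\ref{main}\,a) and~\ref{tails}\,a)}\label{sec3}

We work in the real Hilbert space $\ell^2(G)$ and write $R_gu(x):=u(xg)$, so that $P_\mu=\sum_g\mu(g)R_g$. Let $\eta$ be a second symmetric probability measure on $G$. Denote by $\Pi_\lambda$ the spectral projection of $I-P_\eta$ for the interval $[0,\lambda]$, and set $F(\lambda):=\langle\I_{\id},\Pi_\lambda\I_{\id}\rangle$. Then the function $r$ in \eqref{defGamma} is the return probability of the continuous-time $\eta$-walk, and $\EE\,r(S_t)=\eup^{-\Gamma(t)}$ is that of the subordinate walk. Both assertions will follow from the next criterion.

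\begin{thm}\label{general}
Let $\mu$ be a symmetric generating measure such that
\begin{equation}\label{dom}
    \langle u,(I-P_\mu^2)u\rangle\leq\phi(\lambda)\|u\|^2
    \quad\text{for all $\lambda\in[0,2]$ and $u\in\Pi_\lambda\ell^2(G)$}.
\end{equation}
If $\mu$ is not Liouville, then
$$
    \int_1^\infty\exp\left[-c\,\frac{\Gamma(t)^2}{t}\right]\frac{\dup t}{t}<\infty
    \quad\text{for every $c>\frac1{8h(\mu)}$}.
$$
\end{thm}

We need some standard facts from \cite{KV83}. The Poisson boundary of $\mu$ is a $G$-space $B$ with a probability measure $\omega=\sum_g\mu(g)\,g\omega$. All translates $g\omega$ are equivalent to $\omega$, and they all equal $\omega$ if and only if $\mu$ is Liouville. There is a measurable map $\operatorname{bnd}$ such that the points $\xi_n:=\operatorname{bnd}(g_{n+1},g_{n+2},\dots)\in B$ have law $\omega$ and satisfy $\xi_{n-1}=g_n\xi_n$ a.s. The entropy of the boundary is
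\begin{equation}\label{entropy}
    h(\mu):=\sum_g\mu(g)\int_B\log\frac{\dup g\omega}{\dup\omega}\,\dup g\omega.
\end{equation}
The following lemma is a summable form of the lower bound in Shannon's theorem for random walks \cite{Der80,KV83}. It is the source of the iterated logarithm.

\begin{lem}\label{blocks}
Let $0<h_0<h(\mu)$ and $p(N):=\Prob\big(\mu^N(X_N)\geq\eup^{-h_0N}\big)$. Then
$$
    \sum_{i=0}^\infty\,\max_{2^i\leq N<2^{i+1}}p(N)<\infty.
$$
\end{lem}

\begin{proof}
The sequence $Y_n:=\log\frac{\dup g_n\omega}{\dup\omega}(\xi_{n-1})$ is stationary and ergodic, being a factor of the steps. Given $g_1$, the point $\xi_0$ has law $g_1\omega$. Hence $\EE\,\eup^{-Y_1}\leq1$, the negative part of $Y_1$ is integrable, and $\EE\,Y_1=h(\mu)$. Fix $M$ such that $h_1:=\EE\,(Y_1\wedge M)>h_0$.

Since $\omega\geq\mu^N(g)\,g\omega$, we have $\dup g\omega/\dup\omega\leq1/\mu^N(g)$. With $g=g_{m+1}\cdots g_{m+N}$, the chain rule gives
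\begin{equation}\label{cocycle}
    \sum_{n=m+1}^{m+N}Y_n=\log\frac{\dup g\omega}{\dup\omega}(\xi_m)
    \leq-\log\mu^N(g_{m+1}\cdots g_{m+N})\quad\text{a.s.}
\end{equation}
Let $N_i\in[2^i,2^{i+1})$ be a maximizer of $p$. Let $A_i$ be the event that the right-hand side of \eqref{cocycle}, with $m=2^{i+1}$ and $N=N_i$, is at most $h_0N_i$. Then $\Prob(A_i)=p(N_i)$. The events $A_i$ are independent, because they involve disjoint blocks of steps. By Birkhoff's theorem, the sum of $Y_n\wedge M$ over the $i$th block is $h_1N_i+o(2^i)$ a.s. In view of \eqref{cocycle}, a.s.\ only finitely many $A_i$ occur. The second Borel--Cantelli lemma yields $\sum_i\Prob(A_i)<\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{general}]
Choose $h_0\in(0,h(\mu))$ and $\varepsilon\in(0,1)$ such that $c_0:=(1+\varepsilon)^5/(8h_0)<c$. We proceed in three steps.

\medskip\noindent 1)
We show that, if $F(\lambda)\geq\eup^{-k}$ and $\phi(\lambda)\leq1$, then
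\begin{equation}\label{key}
    (1-\phi(\lambda))^N\leq p(2N)+\eup^{k/2-h_0N},\quad N\in\NN.
\end{equation}
The test vector is $w:=\Pi_\lambda\I_{\id}$, as in the spectral embedding of \cite{LO18}. The projection $\Pi_\lambda$ is symmetric and commutes with left translations. Thus its kernel is $w(x^{-1}y)$, and $w(x)=w(x^{-1})$. From $\Pi_\lambda^2=\Pi_\lambda$ we get
$$
    \langle w,R_gw\rangle=\sum_xw(x^{-1})w(xg)=w(g),\qquad\|w\|^2=w(\id)=F(\lambda).
$$
Consequently, $\psi(g):=\langle w,R_gw\rangle/\|w\|^2$ satisfies $|\psi|\leq1$ and $\|\psi\|^2=1/F(\lambda)\leq\eup^k$. By Jensen's inequality for the spectral measure of $P_\mu^2$ and by \eqref{dom},
$$
    \sum_g\mu^{2N}(g)\psi(g)=\frac{\langle w,P_\mu^{2N}w\rangle}{\|w\|^2}
    \geq\left(\frac{\langle w,P_\mu^2w\rangle}{\|w\|^2}\right)^N\geq(1-\phi(\lambda))^N.
$$
The elements with $\mu^{2N}(g)\geq\eup^{-2h_0N}$ contribute at most $p(2N)$ to the sum on the left. Over the remaining elements we have $\sum\mu^{2N}(g)^2\leq\eup^{-2h_0N}$. By the Cauchy--Schwarz inequality they contribute at most $\eup^{-h_0N}\|\psi\|$. This proves \eqref{key}.

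\medskip\noindent 2)
Let $t$ be large, and let $\Lambda$ be any number with
\begin{equation}\label{range}
    \max\{\Gamma(t),\sqrt t\}\leq\Lambda\leq t^{2/3}.
\end{equation}
Apply Theorem~\ref{moments}\,a) with $L=(1+\varepsilon)\Lambda$ to obtain $\lambda$ and $k$, and put $N:=\lceil(1+\varepsilon)k/(2h_0)\rceil$. We have $k\geq\sqrt t/4$ and $\phi(\lambda)\leq2t^{-1/3}$. So, for all $t$ above a threshold which does not depend on $\Lambda$,
$$
    N\leq\frac{(1+\varepsilon)^2k}{2h_0}
    \quad\text{and}\quad
    1-\phi(\lambda)\geq\eup^{-(1+\varepsilon)\phi(\lambda)}.
$$
Using $k\phi(\lambda)\leq L^2/(4t)$, we see that the left-hand side of \eqref{key} is at least $\exp[-c_0\Lambda^2/t]$. Moreover, $k/2-h_0N\leq-\varepsilon\Lambda/8$ and $\Lambda/(4h_0)\leq2N\leq8\Lambda/h_0$. Therefore,
\begin{equation}\label{qbound}
    \exp\left[-c_0\frac{\Lambda^2}{t}\right]\leq q(\Lambda)
    :=\max_{\Lambda/(4h_0)\leq m\leq8\Lambda/h_0}p(m)+\eup^{-\varepsilon\Lambda/8},
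\end{equation}
where an empty maximum is $0$. By Lemma~\ref{blocks}, the numbers $q_i:=\sup\{q(\Lambda):2^i\leq\Lambda<2^{i+1}\}$, $i\geq0$, are summable.

\medskip\noindent 3)
If $\Gamma(t)\leq\sqrt t$ for arbitrarily large $t$, then \eqref{qbound} with $\Lambda=\sqrt t$ gives $\eup^{-c_0}\leq q(\sqrt t)\to0$, which is absurd. Hence there is a $t_1\geq1$ such that $\Gamma(t)>\sqrt t$ and step 2) applies for all $t\geq t_1$. The set where $\Gamma(t)>t^{2/3}$ gives a finite contribution to the integral. The rest of $[t_1,\infty)$ is the union of the sets
$$
    B_i:=\left\{t\geq t_1:\Gamma(t)\leq t^{2/3},\;2^i\leq\Gamma(t)<2^{i+1}\right\}\subset(0,4^{i+1}),\quad i\geq0.
$$
For $t\in B_i$ we can take $\Lambda=\Gamma(t)$ in \eqref{range} and \eqref{qbound}. This yields
$$
    \int_{B_i}\exp\left[-c\,\frac{\Gamma(t)^2}{t}\right]\frac{\dup t}{t}
    \leq q_i\int_0^{4^{i+1}}\eup^{-(c-c_0)4^i/t}\,\frac{\dup t}{t}
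    =q_i\int_0^4\eup^{-(c-c_0)/s}\,\frac{\dup s}{s}.
$$
Summation over $i$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}\,a)]
Take $\eta=\mu^2$ and $\phi(u)=u$. Then \eqref{dom} holds, $F$ is carried by $[0,1]$, and
$$
    \mu^{2n}(\id)=\int(1-\lambda)^n\,F(\dup\lambda)\leq r(n).
$$
Thus $\Gamma(t)\leq\gamma_\mu(n)$ for $t\leq n$. Pick $c'\in(1/(8h),c)$. For large $n$ and $t\in[n-1,n]$ we have $c'\Gamma(t)^2/t\leq c\,\gamma_\mu(n)^2/n$. So the series converges by Theorem~\ref{general}, applied with $c'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tails}\,a)]
Condition \eqref{tail} does not depend on the finite generating set, and we use $\supp\eta$. Let $u\in\Pi_\lambda\ell^2(G)$. Then
$$
    \sum_s\eta(s)\|u-R_su\|^2=2\langle u,(I-P_\eta)u\rangle\leq2\lambda\|u\|^2.
$$
By the triangle inequality along a shortest word for $g$,
$$
    \|u-R_gu\|^2\leq\min\{4,C\lambda|g|^2\}\,\|u\|^2\leq C_1\big(1-\eup^{-\lambda|g|^2}\big)\|u\|^2,
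$$
where $C_1$ depends only on $\eta$. Since $I-P_\mu^2\leq2(I-P_\mu)$, condition \eqref{dom} holds with
$$
    \phi(\lambda):=C_1\sum_g\mu(g)\big(1-\eup^{-\lambda|g|^2}\big)
    =C_1\lambda\int_0^\infty\eup^{-\lambda y}\,\mu\{g:|g|^2>y\}\,\dup y.
$$
This is the Bernstein function of a compound Poisson subordinator with jumps $|g|^2$. As $\alpha<2$, assumption \eqref{tail} and Karamata's Abelian theorem \cite{BGT87} give $\phi(\lambda)=o\big(\lambda^{\alpha/2}\ell(1/\lambda)\big)$ as $\lambda\downarrow0$.

Next, $r(s)=\EE\,\eta^{N_s}(\id)$, where $N_s$ is a Poisson variable with mean $s$. With probability at least $\frac12-\frac14$, this variable is even and does not exceed $4s$. Hence $r(s)\geq\frac14\eta^{2\lceil2s\rceil}(\id)\geq c\,\eup^{-\theta s^\delta}$ for suitable $c,\theta>0$. By Theorem~\ref{moments}\,b), $\Gamma(t)^2/t=o(\log\log t)$. The integral in Theorem~\ref{general} therefore diverges for every value of the constant, and $\mu$ is Liouville.
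\end{proof}

\section{Examples}\label{sec4}

In this section we prove parts b) of Theorems~\ref{main} and~\ref{tails}. The groups are of lamplighter type, with lamps taking values in a tower of finite fields. The fields are small enough to make returns likely, and just large enough for a positive proportion of the lamp moves to be linearly independent. Detecting positive entropy through independent lamp moves goes back to \cite{KV83,Ers04}. Lamp groups which grow with the spatial scale are a central feature of \cite{BZ21}.

\subsection{A family of solvable groups}

Let $W=\Z\wr\Z$. Its elements are pairs $(d,z)$, where $d:\Z\to\Z$ is finitely supported and $z\in\Z$. The product is $(d,z)(d',z')=(d+d'(\cdot-z),z+z')$. Let $\F$ be the algebraic closure of the field with two elements, and let $V$ be the additive group of finitely supported functions $\Z\to\F$. Every sequence $a=(a_i)_{i\in\Z}$ in $\F\setminus\{0\}$ defines a linear action of $W$ on $V$ by
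\begin{equation}\label{action}
    \big((d,z)\cdot v\big)(y):=v(y-z)\prod_{i\in\Z}a_i^{\,d(y+i)}.
\end{equation}
Let $G_a$ be the subgroup of $V\rtimes W$ generated by
$$
    \mathsf v:=\I_{0}\in V,\qquad\mathsf f:=(\I_0,0)\in W,\qquad\mathsf t:=(0,1)\in W.
$$
It is solvable of derived length at most three, and $\mathsf v$ has order two.

Let $\beta$ be a symmetric probability measure on $\Z$ with $\beta(0)>0$ and $\beta(1)>0$. We denote by $\mu_\beta$ the law of
$$
    \mathsf v^{\epsilon}\,\mathsf f^{\sigma}\,\mathsf t^{\zeta}\,\mathsf f^{\sigma'}\mathsf v^{\epsilon'},
$$
where the five exponents are independent, $\epsilon,\epsilon'$ are uniform on $\{0,1\}$, $\sigma,\sigma'$ are uniform on $\{-1,0,1\}$, and $\zeta$ has law $\beta$. This measure is symmetric and generates $G_a$. It is finitely supported for the lazy walk $\beta_0$, given by $\beta_0(0)=\frac12$ and $\beta_0(\pm1)=\frac14$.

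Let $k_0\leq k_1\leq\dots$ be powers of two. The subfields $\F^{(j)}\subset\F$ with $2^{k_j}$ elements then increase with $j$. Put $I_j:=\{i\in\Z:|i|<2^j\}$ for $j\geq0$, and $I_{-1}:=\emptyset$. We call $a$ \emph{admissible} if $a_i\in\F^{(j)}$ whenever $i\in I_j$.

\begin{prop}\label{prop1}
If $a$ is admissible, then the measure $\eta=\mu_{\beta_0}$ on $G_a$ satisfies
$$
    \gamma_\eta(n)\leq C\left(n4^{-j}+2^jk_j+2^j\log(n+1)\right),\quad n,j\geq1.
$$
\end{prop}

Assume now that the characteristic function of $\beta$ satisfies
\begin{equation}\label{base}
    1-\hat\beta(\xi)\geq\phi(\xi^2),\quad|\xi|\leq\pi,
\end{equation}
for some non-zero Bernstein function $\phi$, and define
$$
    U(m):=\int_0^\pi\frac{\dup\xi}{\phi(\xi^2)+\phi(m^{-2})},\quad m\geq1.
$$
The function $U$ is non-decreasing. By the concavity of $\phi$,
\begin{equation}\label{Ubounds}
    U(m)\leq Cm\quad\text{and}\quad U(xm)\leq x^2U(m),\quad x,m\geq1.
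\end{equation}

\begin{prop}\label{prop2}
Assume that $\beta$ has finite entropy and satisfies \eqref{base}. Let $(\kappa_j)_{j\geq0}$ be a non-decreasing sequence with $\inf_j\kappa_j/(j+1)>0$ and
\begin{equation}\label{kappa}
    \sum_{j=0}^\infty\exp\left[-c\,\frac{\kappa_j}{U(2^j)}\right]<\infty\quad\text{for some $c>0$}.
\end{equation}
Then there are powers of two $k_0\leq k_1\leq\dots$ with $k_j\leq C\kappa_j$, and an admissible sequence $a$, such that the measure $\mu_\beta$ on $G_a$ is not Liouville.
\end{prop}

\subsection{Finitely supported walks}

\begin{proof}[Proof of Theorem~\ref{main}\,b)]
The measure $\beta_0$ satisfies \eqref{base} with $\phi(u)=u/\pi^2$. Take the sequence $(\kappa_j)$ from Lemma~\ref{regular} in the appendix. Since $U(2^j)\leq C2^j$, it meets the assumptions of Proposition~\ref{prop2}. We obtain a group $G_a$ on which $\mu=\mu_{\beta_0}$ is not Liouville. Proposition~\ref{prop1} and \eqref{optimal} give $\gamma_\mu(n)=O(\gamma(n))$.
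\end{proof}

\subsection{Subordinate base walks}

\begin{proof}[Proof of Theorem~\ref{tails}\,b)]
Here $1<\alpha<2$. Let $S$ be the subordinator without drift and with L\'evy measure $y^{-1-\alpha/2}\ell(y)\,\dup y$. By Karamata's theorem \cite{BGT87}, its Bernstein function $\phi_S$ is comparable to $u^{\alpha/2}\ell(1/u)$ on $(0,\pi^2]$. Let $Y$ be an independent simple random walk on $\Z$ in continuous time with jump rate one, and let $\beta$ be the law of $Y_{S_1}$. Then $\beta$ is symmetric, it has full support, and
$$
    \hat\beta(\xi)=\exp[-\phi_S(1-\cos\xi)].
$$
Thus \eqref{base} holds for a small multiple $\phi$ of $\phi_S$. By Chebyshev's inequality, conditionally on $S_1$,
$$
    \beta\{z:|z|>R\}\leq\EE\left(1\wedge\frac{S_1}{R^2}\right)
    \leq2\,\EE\left(1-\eup^{-S_1/R^2}\right)\leq2\phi_S(R^{-2})=O\left(R^{-\alpha}\log\log R\right).
$$
In particular, $\beta$ has a finite first moment and hence finite entropy. Since $\alpha>1$, Karamata's theorem also gives
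$$
    U(m)\leq\frac{1}{m\phi(m^{-2})}+\int_{1/m}^\pi\frac{\dup\xi}{\phi(\xi^2)}\leq C\,\frac{m^{\alpha-1}}{\ell(m)}.
$$
As $\ell(2^j)$ is comparable to $\log(j+2)$, the sequence $\kappa_j:=2^{j(\alpha-1)}$ satisfies \eqref{kappa} for large $c$. Proposition~\ref{prop2} provides a group $G_a$ on which $\mu=\mu_\beta$ is not Liouville. A step of this walk has word length at most $|\zeta|+4$, so $\mu$ has the required tail. Finally, apply Proposition~\ref{prop1} with $2^j$ comparable to $n^{1/(2+\alpha)}$. For $\eta=\mu_{\beta_0}$ on the same group it gives $\gamma_\eta(n)=O(n^{\alpha/(2+\alpha)})=O(n^\delta)$.
\end{proof}

\subsection{Proofs of Propositions~\ref{prop1} and~\ref{prop2}}

Write the $\mu_\beta$-walk as $X_n=(v_n,w_n)$, with $v_n\in V$ and $w_n=(d_n,Z_n)\in W$. Then $Z$ is the $\beta$-walk on $\Z$, and $w$ is a random walk on $W$ whose law does not depend on $a$. The $l$th step adds $\sigma_l$ to $d$ at the site $Z_{l-1}$, and it adds $\sigma_l'$ at the site $Z_l$. In particular, $|d_n(y)|\leq2n$. Collecting the exponents of $\mathsf v$, we find for $n\geq1$
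\begin{equation}\label{lamps}
    v_n=\sum_{l=0}^n\epsilon_l^*\,(w_l\cdot\mathsf v),
\end{equation}
where $\epsilon_0^*,\dots,\epsilon_n^*$ are independent fair bits, independent of $w$. By \eqref{action}, the function $w_l\cdot\mathsf v$ is supported at the point $Z_l$, where it takes the value $\prod_ia_i^{d_l(Z_l+i)}$.

\begin{proof}[Proof of Proposition~\ref{prop1}]
Let $A$ be the event that $Z_0,\dots,Z_n\in I_{j-1}$. The function $\cos(\pi z/2^j)$ is an eigenfunction of the lazy walk killed outside $I_{j-1}$, with eigenvalue $\cos^2(\pi/2^{j+1})$. It is maximal at $0$, and so
$$
    \Prob(A)\geq\cos^{2n}(\pi/2^{j+1})\geq\eup^{-Cn4^{-j}}.
$$
On $A$, all $d_l$ with $l\leq n$ are supported in $I_{j-1}$. Hence $d_l(Z_l+i)\neq0$ implies $i\in I_j$. By \eqref{lamps}, $v_n$ is supported in $I_{j-1}$ and takes values in $\F^{(j)}$. Thus, on $A$, the position $X_n$ lies in a fixed set $D$ with
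$$
    |D|\leq2^{k_j2^j}\,(4n+1)^{2^j}\,2^j.
$$
By symmetry and the Cauchy--Schwarz inequality, $\eta^{2n}(\id)=\sum_x\eta^n(x)^2\geq\Prob(A)^2/|D|$. The claim follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop2}]
All spans are taken over the field with two elements. We write $a^d:=\prod_ia_i^{d(i)}$. The proof has four steps.

\medskip\noindent 1)
By \eqref{lamps}, given the path $w$, the vector $v_n$ is uniformly distributed on $\spn\{w_l\cdot\mathsf v:0\leq l\leq n\}$. The dimension of this space is the number of $l\leq n$ such that $w_l\cdot\mathsf v\notin\spn\{w_m\cdot\mathsf v:l<m\leq n\}$. Applying $w_l^{-1}$, we see that each of these events has probability at least
$$
    \varrho(a):=\Prob\big(\mathsf v\notin\spn\{w_m\cdot\mathsf v:m\geq1\}\big)
    =\Prob\big(1\notin\spn\{a^{d_m}:m\geq1,\;Z_m=0\}\big).
$$
Conditioning does not increase entropy, so $H(\mu_\beta^n)\geq n\varrho(a)\log2$. Since $H(\mu_\beta)<\infty$, we get $h(\mu_\beta)\geq\varrho(a)\log2$. It is therefore enough to find an admissible $a$ with $\varrho(a)>0$.

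\medskip\noindent 2)
For $j\geq-1$ let
$$
    T_j:=\{l\geq1:Z_l=0,\;\supp d_l\subset I_j\},\qquad D_j:=\max(T_j\cup\{0\}),\qquad M_j:=1+\EE\,|T_j|.
$$
We claim that
\begin{equation}\label{visits}
    M_j\leq CU(2^j)\quad\text{and}\quad\EE\,D_j\leq C16^j,\quad j\geq0.
\end{equation}
Let $Q_l$ be the number of distinct points of $\{Z_0,\dots,Z_l\}$ outside $I_j$. Given $Z$, the values of $d_l$ at these points are independent. Each of them is a non-empty sum of independent uniform variables on $\{-1,0,1\}$, so it vanishes with probability at most $\frac13$. Hence
$$
    \Prob(l\in T_j\mid Z)\leq\I_{\{Z_l=0\}}3^{-Q_l}.
$$
Let $\tau_i$ be the first $l$ with $Q_l=i$. Then $\tau_{i+1}$ is the first time after $\tau_i$ at which $Z$ leaves the set $I_j\cup\{Z_0,\dots,Z_{\tau_i}\}$. This set has at most $2^{j+1}+i\leq(2+i)2^j$ points. The strong Markov property, Lemma~\ref{green} and \eqref{Ubounds} give
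$$
    M_j\leq\sum_{i=0}^\infty3^{-i}\,U\big((2+i)2^j\big)\leq CU(2^j).
$$
In the same way, $\EE(\tau_{i+1}-\tau_i)^2\leq C(2+i)^416^j$. By Minkowski's inequality, $\EE\,\tau_{i+1}^2\leq C(2+i)^616^j$, and so
$$
    \EE\,D_j\leq\EE\sum_{l\geq1}l\,3^{-Q_l}\leq\sum_{i=0}^\infty3^{-i}\,\EE\,\tau_{i+1}^2\leq C16^j.
$$
This proves \eqref{visits}.

The set $T_j$ consists of the times of return of $w$ to a subgroup of $W$. By the strong Markov property, $|T_j|$ is geometric:
\begin{equation}\label{geom}
    \Prob(|T_j|\geq m)=(1-1/M_j)^m,\quad m=0,1,2,\dots.
\end{equation}
As $M_{-1}\leq M_0<\infty$, it follows in particular that $\Prob(T_{-1}\neq\emptyset)<1$.

\medskip\noindent 3)
Let $K\geq1/\kappa_0$, and let $k_j$ be the least power of two with $k_j\geq K\kappa_j$. Then $k_j\leq2K\kappa_j$. Choose $a$ at random, independently of the walk: the $a_i$ are independent, and $a_i$ is uniform on $\F^{(j)}\setminus\{0\}$ for $i\in I_j\setminus I_{j-1}$. From now on $\Prob$ refers to both $a$ and $w$. The events
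$$
    E_j:=\big\{1\in\spn\{a^{d_l}:l\in T_j\}\big\},\quad j\geq-1,
$$
increase with $j$, and $E_{-1}=\{T_{-1}\neq\emptyset\}$. Every $d_l$ is finitely supported, and so
\begin{equation}\label{average}
    \EE\,\varrho(a)=1-\Prob\Big(\bigcup_jE_j\Big).
\end{equation}

Fix $j\geq0$, and condition on $w$ and on $(a_i)_{i\in I_{j-1}}$. These data determine whether $E_{j-1}$ occurs; assume that it does not. If $E_j$ occurs, then
$$
    1+\sum_{l\in J}a^{d_l}=0\quad\text{for some $J\subset T_j$}.
$$
For fixed $J$, the left-hand side is a Laurent polynomial over $\F$ in the $2^j$ variables $a_i$, $i\in I_j\setminus I_{j-1}$. Its constant term is $1+\sum_{l\in J\cap T_{j-1}}a^{d_l}$, which is not zero because $E_{j-1}$ fails. All exponents lie in $[-2D_j,2D_j]$. After multiplication by a monomial we get a non-zero polynomial of total degree at most $2^{j+2}D_j$. By the Schwartz--Zippel lemma \cite{Sch80}, it vanishes with conditional probability at most $2^{j+2}D_j/(2^{k_j}-1)$. If $|T_j|\leq k_j/2$, then there are at most $2^{k_j/2}$ choices of $J$. Together with \eqref{visits} and \eqref{geom}, this yields
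\begin{align*}
    \Prob(E_j\setminus E_{j-1})
    &\leq\Prob(|T_j|>k_j/2)+2^{j+3-k_j/2}\,\EE\,D_j\\
    &\leq\exp\left[-\frac{K\kappa_j}{CU(2^j)}\right]+C\,32^j\,2^{-K\kappa_j/2},
\end{align*}
where $C$ does not depend on $j$ or $K$.

\medskip\noindent 4)
By \eqref{kappa} and $\inf_j\kappa_j/(j+1)>0$, the last bound is summable in $j$ for large $K$. By dominated convergence, its sum tends to $0$ as $K\to\infty$. The probability $\Prob(E_{-1})<1$ does not depend on $K$. Hence $\Prob(\bigcup_jE_j)<1$ if $K$ is large enough. By \eqref{average}, some admissible $a$ satisfies $\varrho(a)>0$, and step 1) finishes the proof.
\end{proof}

\appendix

\section{}\label{app}

\begin{lem}\label{green}
Assume \eqref{base}. Let $A\subset\Z$ have at most $m$ points, and let $\tau$ be the exit time of the $\beta$-walk from $A$. For any starting point in $A$, the expected number of visits to a given point before $\tau$ is at most $U(m)$, and $\EE\,\tau^2\leq2m^2U(m)^2$.
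\end{lem}

\begin{proof}
Fix $x\in A$, and let $u(y)$ be the expected number of visits to $x$ before $\tau$ when the walk starts at $y$. Then $u\leq u(x)$, the function $u$ vanishes outside $A$, and $u-\beta*u=\I_x$ on $A$. By Parseval's identity,
$$
    u(x)=\frac1{2\pi}\int_{-\pi}^\pi(1-\hat\beta)\,|\hat u|^2\,\dup\xi
    \geq\frac1{2\pi}\int_{-\pi}^\pi\phi(\xi^2)\,|\hat u|^2\,\dup\xi.
$$
Since $|\hat u|^2\leq m\|u\|^2$, the frequencies $|\xi|\leq1/m$ carry at most the fraction $1/\pi$ of $\|u\|^2$. Hence $u(x)\geq\frac12\phi(m^{-2})\|u\|^2$. Fourier inversion and the Cauchy--Schwarz inequality give
$$
    u(x)^2\leq\frac{U(m)}{\pi}\cdot\frac1{2\pi}\int_{-\pi}^\pi\left(\phi(\xi^2)+\phi(m^{-2})\right)|\hat u|^2\,\dup\xi
    \leq\frac3\pi\,U(m)\,u(x).
$$
Thus $u\leq U(m)$. Summing over $x$, we get $\EE\,\tau\leq mU(m)$ for every starting point. By the Markov property,
$$
    \EE\,\tau^2\leq2\sum_{l\geq0}\EE(\tau-l)^+\leq2mU(m)\sum_{l\geq0}\Prob(\tau>l)\leq2m^2U(m)^2.\qedhere
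$$
\end{proof}

\begin{lem}\label{regular}
Let $\gamma$ be as in Theorem~\ref{main}\,b). There is a non-decreasing sequence $(\kappa_j)_{j\geq0}$ such that $\inf_j2^{-j}\kappa_j>0$, $\sum_j\exp[-2c\,2^{-j}\kappa_j]<\infty$, and
\begin{equation}\label{optimal}
    \min_{j\geq1}\left(n4^{-j}+2^j\kappa_j+2^j\log(n+1)\right)=O(\gamma(n)).
\end{equation}
\end{lem}

\begin{proof}
Replacing $\gamma(n)$ by $\gamma(n)\wedge n^{2/3}$ preserves the assumptions. We may thus assume that the non-decreasing function $\rho(n):=n/\gamma(n)$ tends to infinity. As noted before Corollary~\ref{cor}, $\gamma(n)/\sqrt n\to\infty$. Set
$$
    n_j:=\min\{n:\rho(n)\geq4^j\},\qquad m_j:=4^{-j}\gamma(n_j)\geq\gamma(n_j)^2/n_j.
$$
We have $\rho(n')\leq2\rho(n)$ whenever $n'\leq2n$. For large $j$, this gives first $\rho(n_j)<2\cdot4^j$ and then $n_{j+1}>2n_j$. The intervals $(n_j/2,n_j]$ are therefore eventually disjoint. The $j$th of them contributes at least $\frac12\eup^{-2cm_j}$ to the series in \eqref{test}. Hence $\sum_j\eup^{-2cm_j}<\infty$, and $m_*:=\inf_jm_j>0$.

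The sequence $\kappa_j:=\min_{i\geq j}2^im_i$ is non-decreasing, satisfies $\kappa_j\geq m_*2^j$, and
$$
    \sum_{j\geq0}\eup^{-2c\,2^{-j}\kappa_j}
    \leq\sum_{i\geq0}\sum_{l\geq0}\eup^{-2c\,2^lm_i}
    \leq\sum_{i\geq0}\eup^{-2cm_i}\sum_{l\geq0}\eup^{-2c(2^l-1)m_*}<\infty.
$$
For large $n$, choose $j\geq1$ with $n_j\leq n<n_{j+1}$. Then $n4^{-j}<4\gamma(n)$ and $2^j\kappa_j\leq\gamma(n_j)\leq\gamma(n)$. Moreover, $2^j\leq\sqrt{\rho(n)}\leq n^{1/4}$, so that $2^j\log(n+1)=O(\gamma(n))$. This proves \eqref{optimal}.
\end{proof}

\end{document}
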